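# Extensive chaos in a weakly damped lattice of pendula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a lattice of $N$ coupled pendula in contact with a Langevin thermostat is extensively chaotic. At any temperature, the sum of its $N$ largest Lyapunov exponents is at least $N\gamma^\alpha$, with $\alpha<1$, once the friction $\gamma$ is below a threshold that does not depend on $N$. The coupling is inertial, as in arrays of Josephson junctions, and must be smaller than a constant independent of both $N$ and $\gamma$. The proof resembles the adjoint method but works in arbitrarily high dimension. It uses an explicit corrector for a slightly modified linearisation, and no information on the stationary measure of the tangent process is needed.

**Keywords:** Adjoint method · Lyapunov exponents · Langevin dynamics · Extensive chaos · Poisson problem

**Mathematics Subject Classification (2020):** 37H15 · 60H10 · 82C31 · 70K55

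## 1 Introduction

We study the stochastic flow $(\varphi_t)_{t\ge0}$ on $\mathbb T^N\times\mathbb R^N$ generated by

$$
dq_t=y_t\,dt,\qquad dy_t=(M\sin q_t-\gamma y_t)\,dt+\sqrt{2\gamma\Theta}\,M^{1/2}dB_t. \tag{1}
$$

Here $B$ is a standard Brownian motion in $\mathbb R^N$, the sine acts coordinatewise, $\gamma\in(0,1]$ is the friction and $\Theta>0$ is the temperature. We take $M=I+\varepsilon J$ with $0\le\varepsilon\le1/2$. The matrix $J$ is symmetric with zero diagonal, has at most $\Delta$ nonzero entries in each row, and satisfies $\sum_k|J_{jk}|\le1$. Two sites $j,k$ are neighbours if $J_{jk}\ne0$. This covers finite pieces of lattices of any dimension.

With $p=M^{-1}y$, equation (1) is the Langevin dynamics of

$$
H(q,p)=\tfrac12\,p\cdot Mp+\sum_j\cos q_j .
$$

This is the classical Hamiltonian of capacitively coupled Josephson junctions [7], with angles measured from the upright position. The Gibbs measure, proportional to $e^{-H/\Theta}$, is the unique stationary measure (see e.g. [13]), and we always start the process from it. The Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_{2N}$ are determined by

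$$
\Sigma_k:=\lambda_1+\dots+\lambda_k=\lim_{t\to\infty}\frac1t\,\mathbb E\log\|\wedge^kD\varphi_t\|.
$$

A thermostat can suppress chaos, and trajectories driven by the same noise are known to synchronise in molecular dynamics simulations [19]. For weak friction one expects the opposite. Moreover, since the work of Ruelle [17] and the simulations of Livi, Politi and Ruffo [15], chaos in large systems is expected to be *extensive*: the number and the sum of the positive exponents should be proportional to $N$. The problem is to prove this for an interacting Hamiltonian system, with a friction threshold that survives the limit $N\to\infty$.

For one degree of freedom, the weak-friction limit was analysed by Baxendale and Goukasian [4]. Breden, Chu, Lamb and Rasmussen [9] proved by computer assistance that a single randomly forced pendulum is chaotic at a specific set of parameters. In higher dimension, the main tool is the Fisher information method of Bedrossian, Blumenthal and Punshon-Smith [5], which proves $\lambda_1>0$ for the Lorenz 96 model and for Galerkin–Navier–Stokes systems [6]. Its thresholds come from compactness in a fixed dimension, and [5, Section 1.3] names many-particle systems with weak dissipation as a class that these ideas are unlikely to cover on their own.

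Recent work on the stochastic Navier–Stokes equations gives finiteness of the top exponent [11] and unique ergodicity of the projective process [14, 16], but not its sign. Several positive exponents, or extensive entropy, are known when there are invariant cones or strong stretching on most of phase space [8, 10, 18]. System (1) has neither.

We solve the problem for (1). To our knowledge, this is the first proof of chaos for a weakly thermostatted Hamiltonian lattice with a threshold independent of its size.

### 1.1 A method to bound Lyapunov exponents uniformly in the dimension

The adjoint method [3] rests on the fact that a Furstenberg–Khasminskii integrand $Q$ has the same stationary mean as $Q-\mathcal Lu$, where $\mathcal L$ is the generator of the tangent process. Our argument resembles that of [9], where $u$ only has to solve the Poisson equation approximately. A pointwise bound on $Q-\mathcal Lu$ then bounds the exponent, whatever the stationary measure is. In [9], $u$ is found numerically, which is impossible for unbounded $N$.

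Write a tangent vector as $\delta q=e^{-\gamma t/2}w$ and put $\pi=M^{-1}\dot w$. The linearisation of (1) becomes the Hamiltonian system

$$
\dot w=M\pi,\qquad \dot\pi=Kw,\qquad K=\operatorname{diag}(\cos q_t)+\tfrac{\gamma^2}{4}M^{-1}. \tag{2}
$$

Its exponents are $\lambda_i+\gamma/2$, so $\lambda_i+\lambda_{2N+1-i}=-\gamma$. Its propagator satisfies

$$
\|\Phi_{s,t}\|\le e^{(1+(\varepsilon+\gamma)/2)|t-s|}. \tag{3}
$$

Complex solutions of (2) conserve the flux $Y=\operatorname{Im}(\bar w\cdot\pi)$. Let the columns of $X$ span an $N$-dimensional space on which $Y$ is positive, with Gram matrix $\mathbf Y$. The growth rate of $N$-volumes is $Q=\frac{d}{dt}\frac12\log\det X^*X$, and

$$
u=\tfrac12\log\det X^*X-\tfrac12\log\det\mathbf Y\ \ge 0
$$

solves $\mathcal Lu=Q$ exactly. This gives only $\Sigma_N\ge-N\gamma/2$, because $u$ is unbounded and the subspace may escape to where it is infinite.

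We therefore add weak *absorbers* to (2), at rare and carefully selected places. For the modified equation, $u$ is an approximate corrector, and its residual is nonnegative on each time block and can be bounded below explicitly. The noise guarantees that the modification barely changes the exponents.

The positivity of the flux is classical in Weyl–Kotani theory [12]. Our estimate of the effect of an absorber is a fractional moment bound in the manner of [1, 2].

### 1.2 Results obtained with this method

**Theorem 1.** *For every $\alpha\in(1/2,1)$ there is $\varepsilon_0>0$ with the following property. For every $\Theta>0$ and $\Delta$ there is $\gamma_0>0$ such that, for all $N\ge1$, all $J$ as above, all $\varepsilon\le\varepsilon_0$ and all $\gamma\le\gamma_0$,*

$$
\lambda_1+\dots+\lambda_N\ge N\gamma^\alpha .
$$

**Corollary 2.** *In this situation $\lambda_1\ge\gamma^\alpha$, at least $N\gamma^\alpha/2$ exponents are positive, and their sum lies between $N\gamma^\alpha$ and $2N$. The Lyapunov dimension is at least $(2-\gamma^{1-\alpha})N$.*

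*Proof.* By (3), every exponent is at most $2$, and by the pairing at most $N$ of them are positive. This gives the first assertions. For $k\le N$ we have $\Sigma_k\ge k\gamma^\alpha$, so the pairing yields $\Sigma_{2N-k}\ge-N\gamma+k\gamma^\alpha$. The Lyapunov dimension is the largest zero of the linear interpolation of $k\mapsto\Sigma_k$, and the last assertion follows. ∎

The coupling stays fixed as $\gamma\to0$, so it is eventually much larger than the exponent of a single pendulum. Theorem 1 is therefore not a perturbation of the uncoupled case.

The exponent $1/2$ arises as follows. A pendulum stays near the upright position for a time $T$ with probability about $e^{-T}$, and then stretches tangent vectors by $e^T$. Noise of size $\sqrt\gamma$ prevents this stretching from being undone once $e^T\gg\gamma^{-1/2}$. Such events occur at a rate close to $\sqrt\gamma$ per site, which beats the friction.

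Section 2 bounds $\Sigma_N$ from below by a finite-time quantity. Section 3 estimates this quantity and proves Theorem 1. Section 4 lists what remains open.

## 2 A lower bound with absorbers

### 2.1 General framework

In this section we only use that $M$ is symmetric and $\frac12\le M\le\frac32$. Define the response matrix of (2) by

$$
R_{ji}(t,s)=\frac{\partial w_j(t)}{\partial\pi_i(s)} .
$$

Fix $T,\tau>0$ and $\delta\in(0,1]$. We call $[-\tau,T+\tau]$ a *slot*, and $[-\tau,0]$ and $[T,T+\tau]$ its entrance and exit *windows*.

Let $\mathcal A,\mathcal B$ be sets of sites that are measurable functions of $q|_{[0,T]}$, and put $n=\mathbb E(|\mathcal A|+|\mathcal B|)$. Let $\mathcal A'\subset\mathcal A$ consist of the sites with $|\sin q_i|\ge\delta$ throughout the entrance window. Define $\mathcal B'\subset\mathcal B$ likewise with the exit window. Finally, let $\hat R$ be the $\mathcal B'\times\mathcal A'$ block of the average of $R(t,s)$, where $s$ and $t$ range over the middle thirds of the entrance and exit windows.

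**Proposition 3.** *There is an absolute constant $\tau_0>0$ such that the following holds. Let $\tau\le\tau_0$, $\kappa\in(0,1/2]$, $r:=(\gamma\tau^3)^{1/2}\le\delta/6$ and $0<\eta\le\delta\tau r$. Assume that $\eta\|\hat R\|\le1$ almost surely. Then*

$$
(T+2\tau)\Big(\Sigma_N+\frac{N\gamma}2\Big)\ge\frac{\eta^2}{16}\,\mathbb E\|\hat R\|_{\rm HS}^2-CN\Big(\frac nN\Big)^{1-\kappa}\Big(\frac{\eta}{\delta\tau r}\Big)^{1/4},
$$

*where $C$ depends only on $\Theta$ and $\kappa$.*

To prove this, let $[t_0,t_1]$ be a union of $m$ consecutive translates of the slot, and apply the same selection rule in each. An *absorber* is a pair $a=(j,I)$ of a site and a window. Let $f_a$ be $3e_j/\tau$ on the middle third of $I$ and zero elsewhere. With $\langle f,w\rangle=\int\bar f\cdot w\,dt$, the number $\langle f_a,w\rangle$ is an average of $w_j$.

Let $E_a$ be the event that $j$ belongs to the set $\mathcal A$ or $\mathcal B$ attached to $I$. Let $S_*$ be the random set of absorbers for which $E_a$ holds and $|\sin q_j|\ge\delta$ on $I$. For any set $S$ of absorbers, put

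$$
D_Sw=-M^{-1}\ddot w+Kw+i\eta\sum_{a\in S}f_a\langle f_a,w\rangle .
$$

Suppose that $D_Sw=0$ on a window, and let $\tilde w$ solve (2) with the same Cauchy data at one end of it. Let $\mu,\tilde\mu$ be the vectors of their averages at the absorbers of $S$ in this window. Duhamel's formula gives

$$
\tilde\mu=(1+i\eta\mathcal G)\mu,\qquad\|\mathcal G\|\le C_0\tau, \tag{4}
$$

with $C_0$ absolute. We take $\tau_0\le 1$ so small that $C_0\tau_0\le1/4$. Then the Cauchy problem for $D_S$, with or without a source, is uniquely solvable in both directions, and $|\mu|^2\ge\frac12|\tilde\mu|^2$. The same holds for complex symmetric $K$ with $\|K\|\le3$.

On an interval $[s,t]$ whose endpoints are not interior to windows, integration by parts gives

$$
\operatorname{Im}\langle w,D_Sw\rangle=Y(s)-Y(t)+\eta\sum_{a}|\langle f_a,w\rangle|^2+\langle w,(\operatorname{Im}K)w\rangle, \tag{5}
$$

where the sum is over the absorbers of $S$ in $[s,t]$. For real $K$, the flux of a solution of $D_Sw=0$ therefore increases across each window. Since the added term is symmetric, the bilinear form $\Omega(x,x')=w\cdot\pi'-\pi\cdot w'$ of two solutions is unchanged across each window.

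Let $(W,\Pi)$ be the matrix solution of $D_SW=0$ with $W(t_0)=I$ and $\Pi(t_0)=iI$, and set

$$
F_S=\det\big(W(t_1)-i\Pi(t_1)\big).
$$

Without absorbers, $|F_\emptyset|\le2^N\|\wedge^N\Phi_{t_0,t_1}\|$. Hence

$$
\limsup_{m\to\infty}\frac1m\,\mathbb E\log|F_\emptyset|\le(T+2\tau)\Big(\Sigma_N+\frac{N\gamma}2\Big). \tag{6}
$$

### 2.2 The residual of the corrector

**Lemma 4.** *Almost surely, $\log|F_{S_*}|\ge\frac{\eta^2}{16}\sum_{\rm slots}\|\hat R\|_{\rm HS}^2$.*

*Proof.* Let $\mathbf Y(t)$ be the Gram matrix of the flux on the columns of $(W,\Pi)$. Then $\mathbf Y(t_0)=I$, and $\mathbf Y$ is positive definite outside the windows by (5). Since

$$
|w-i\pi|^2=|w|^2+|\pi|^2+2Y\ge4Y,
$$

we have $|F_{S_*}|^2\ge\det\mathbf Y(t_1)$. It suffices to show that $\log\det\mathbf Y$ increases by at least $\frac{\eta^2}8\|\hat R\|_{\rm HS}^2$ across each slot.

On the central part $[0,T]$ of a slot, the columns agree with solutions of (2). Extend these solutions to the whole slot and let $\Lambda$ be their span. It has dimension $N$, the form $\Omega$ vanishes on it, and $Y$ is positive on it. For $i\in\mathcal A'$ and $j\in\mathcal B'$, let $\ell_i$ and $\ell'_j$ be the corresponding window averages, viewed as real linear functionals on solutions of (2). By (4) and (5), the fluxes at the two ends of the slot satisfy, as forms on $\Lambda$,

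$$
0<Y_{\rm start}\le Y-\frac\eta2\sum_i|\ell_i|^2,\qquad Y_{\rm end}\ge Y+\frac\eta2\sum_j|\ell_j'|^2 . \tag{7}
$$

Choose a $Y$-orthonormal basis $x_1,\dots,x_N$ of $\Lambda$ and put $|\ell|_\Lambda^2=\sum_k|\ell(x_k)|^2$. We have $\Omega(x_k,x_l)=0$ and $\Omega(\bar x_k,x_l)=2i\delta_{kl}$, so the real and imaginary parts of the $x_k$ form a symplectic basis. The Poisson bracket of two real functionals therefore obeys the uncertainty inequality

$$
|\{\ell,\ell'\}|=\Big|\sum_k\operatorname{Im}\big(\overline{\ell(x_k)}\,\ell'(x_k)\big)\Big|\le|\ell|_\Lambda|\ell'|_\Lambda .
$$

Moreover $\{w_i(s),w_j(t)\}=R_{ji}(t,s)$, so $\{\ell_i,\ell_j'\}=\hat R_{ji}$.

The first part of (7) gives $|\sum_i\xi_i\ell_i|_\Lambda^2\le2|\xi|^2/\eta$ for real $\xi$. Taking the supremum over unit vectors $\xi$ in the uncertainty inequality, we obtain, for real $\zeta$,

$$
\Big|\sum_j\zeta_j\ell_j'\Big|_\Lambda^2\ge\frac\eta2|\hat R^{\top}\zeta|^2 .
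$$

In other words, the nonnegative matrix $\Gamma_{jj'}=\sum_k\overline{\ell'_j(x_k)}\,\ell'_{j'}(x_k)$ satisfies $\operatorname{Re}\Gamma\ge\frac\eta2\hat R\hat R^\top$.

For nonnegative matrices, $\det(1+P+P')\le\det(1+P)\det(1+P')$. Applying this to $\frac\eta2\Gamma$ and its complex conjugate, and using (7), we get

$$
\frac{\det Y_{\rm end}}{\det Y_{\rm start}}\ge\det\Big(1+\frac\eta2\Gamma\Big)\ge\det(1+\eta\operatorname{Re}\Gamma)^{1/2}\ge\det\Big(1+\frac{\eta^2}2\hat R\hat R^\top\Big)^{1/2}.
$$

Since $\eta\|\hat R\|\le1$ and $\log(1+x)\ge x/2$ on $[0,1]$, the claim follows. ∎

### 2.3 The error made by adding an absorber

Impose the boundary conditions $\pi(t_0)=iw(t_0)$ and $\pi(t_1)=-iw(t_1)$. If $\operatorname{Im}K\ge0$, then (5) gives

$$
\operatorname{Im}\langle w,D_Sw\rangle\ge|w(t_0)|^2+\langle w,(\operatorname{Im}K)w\rangle . \tag{8}
$$

A solution of the homogeneous boundary value problem thus has zero Cauchy data and vanishes. So $F_S\neq0$, and the boundary value problem has a solution operator $G_S$.

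**Lemma 5.** *For $a\notin S$, let $g=\langle f_a,G_Sf_a\rangle$. Then*

$$
\log|F_{S\cup\{a\}}|-\log|F_S|\le\log(1+\eta|g|)+C\eta
$$

*with an absolute constant $C$.*

*Proof.* Let $w^0$ solve $D_Sw^0=f_a$ with zero Cauchy data at $t_0$, and put $g^0=\langle f_a,w^0\rangle$. The function $w^0$ vanishes before the window of $a$, so Duhamel's formula gives $|g^0|\le2C_0\tau\le1/2$.

Write $b(w)=w(t_1)-i\pi(t_1)$, $\mathbf B=b(W)$ and $\ell=\langle f_a,W\rangle$, a row vector. The matrix solution for $S\cup\{a\}$ is $W-i\eta(1+i\eta g^0)^{-1}w^0\ell$. Also $G_Sf_a=w^0-W\mathbf B^{-1}b(w^0)$, so that $g=g^0-\ell\mathbf B^{-1}b(w^0)$. The formula for the determinant of a rank-one perturbation gives

$$
\frac{F_{S\cup\{a\}}}{F_S}=1-\frac{i\eta\,\ell\mathbf B^{-1}b(w^0)}{1+i\eta g^0}=\frac{1+i\eta g}{1+i\eta g^0}. \qquad ∎
$$

Fix a deterministic ordering of all absorbers. Let $g_a=\langle f_a,G_Sf_a\rangle$, where $S$ consists of the elements of $S_*$ that precede $a$.

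**Lemma 6.** *For every absorber $a$,*

$$
\mathbb E\big[\mathbf 1_{a\in S_*}\log(1+\eta|g_a|)\big]\le C\,\mathbb P(E_a)^{1-\kappa}\Big(\frac\eta{\delta\tau r}\Big)^{1/4}.
$$

*Proof.* Let $a=(j,I)$. Choose a smooth $\chi$ with $0\le\chi\le1$, supported in the interior of $I$ and equal to $1$ on its middle third, such that $|\dot\chi|\le C/\tau$ and $|\ddot\chi|\le C/\tau^2$. Put $q^z=q+z\chi e_j$.

This shift changes neither the event $E_a$ nor the set $S_*\setminus\{a\}$. Indeed, the sets $\mathcal A,\mathcal B$ depend only on the path outside the windows, and every other absorber tests a different site or a different window.

*A pathwise bound.* Suppose that $a\in S_*$ for the path $q^{z_0}$, for some $z_0\in[0,r]$. Since $3r\le\delta/2$, the function $\sin(q_j+x\chi)$ has constant sign and modulus at least $\delta/2$ on $I$ for all real $|x|\le2r$. Now

$$
\operatorname{Im}\cos(q_j+z\chi)=-\sin(q_j+\chi\operatorname{Re}z)\sinh(\chi\operatorname{Im}z).
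$$

On one of the two closed halves $U$ of the disc $|z|\le2r$, this is at least $\frac\delta2\chi|\operatorname{Im}z|$.

Keep $S$ fixed and let $g(z)$ be the value of $g_a$ computed with $q^z$. By (8), it is continuous on $U$ and holomorphic in the interior. Applying (8) to $w=G_Sf_a$ and using Jensen's inequality gives

$$
-\operatorname{Im}g(z)\ge\frac\delta2|\operatorname{Im}z|\int\chi|w_j|^2\ge\frac{\delta\tau}6|\operatorname{Im}z|\,|g(z)|^2 .
$$

Thus $\operatorname{Im}g\le0$ on $U$, and $|g|\le6/(\delta\tau r)$ at the point $\pm ir$ of $U$.

The function $\operatorname{Re}\sqrt{ig}$ is harmonic and lies between $|g|^{1/2}/\sqrt2$ and $|g|^{1/2}$. The harmonic measure of $U$ seen from $\pm ir$ has density at least $c/r$ on $[0,r]$. Hence

$$
\frac1r\int_0^r|g(z)|^{1/2}dz\le C(\delta\tau r)^{-1/2}.
$$

Write $\Psi=\mathbf 1_{a\in S_*}\log(1+\eta|g_a|)$. We have $\log(1+x)^{1/(1-\kappa)}\le Cx^{1/2}$ for $x\ge0$, so for every path

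$$
\frac1r\int_0^r\Psi(q^z)^{1/(1-\kappa)}dz\le C\,\mathbf 1_{E_a}\Big(\frac\eta{\delta\tau r}\Big)^{1/2}. \tag{9}
$$

*Change of measure.* For $z\in[0,r]$, the path $q^z$ solves (1) with $B$ replaced by $B+\int h^z\,dt$, where

$$
\sqrt{2\gamma\Theta}\,M^{1/2}h^z=z(\ddot\chi+\gamma\dot\chi)e_j-M(\sin q^z-\sin q).
$$

The process $h^z$ is adapted and supported in $I$, and $\int|h^z|^2\le Cr^2/(\gamma\tau^3)=C$. By Girsanov's theorem, $\mathbb E\Psi(q)=\mathbb E[\Psi(q^z)Z_z]$ for a density $Z_z$ with $\mathbb EZ_z^{1/\kappa}\le C$.

Average this identity over $z\in[0,r]$, and apply Hölder's inequality and (9). This proves the lemma with exponent $(1-\kappa)/2$ in place of $1/4$, which is stronger because $\eta\le\delta\tau r$. ∎

*Proof of Proposition 3.* Add the elements of $S_*$ one at a time. Each slot has $2N$ possible absorbers, and the probabilities of their events $E_a$ sum to $n$. By Lemmas 5 and 6 and concavity,

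$$
\mathbb E\log|F_{S_*}|-\mathbb E\log|F_\emptyset|\le CmN\Big(\frac nN\Big)^{1-\kappa}\Big(\frac\eta{\delta\tau r}\Big)^{1/4}.
$$

The terms $C\eta$ from Lemma 5 have been absorbed in the right-hand side. Now use Lemma 4, stationarity and (6). ∎

## 3 The lattice of pendula

### 3.1 Stretching near the upright position

Fix $\varrho=10^{-3}$ and $\delta=\varrho/40$.

**Proposition 7.** *For every $\kappa\in(0,1/2)$ there is $\varepsilon_0>0$, and for all $\Theta,\Delta$ there are $c,\gamma_0,T_0>0$, such that the following holds. Let $\varepsilon\le\varepsilon_0$, $\gamma\le\gamma_0$ and $T_0\le T\le\log(1/\gamma)$. For each site $i$, with probability at least $ce^{-(1+\kappa)T}$, there is a site $j$ such that*

$$
|R_{ji}(T,0)|\ge e^{(1-\kappa)T},\qquad|\sin q_i(0)|\ge2\delta,\qquad|\sin q_j(T)|\ge2\delta. \tag{10}
$$

It is not enough to keep pendulum $i$ upright, since a neighbour may stretch just as fast and eventually cancel its tangent vector. We follow a curve of initial conditions, reparametrised in the manner of [20], and repeatedly switch to the site where its derivative is largest.

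*Proof.* Write a tangent vector to (1) as $x=(x_l)_l$ with $x_l=(v_l,\dot v_l)$, and put $\|x\|=\max_l|x_l|$. It solves $\ddot v+\gamma\dot v=M\operatorname{diag}(\cos q)v$. If $\psi_l$ is the polar angle of $x_l$, then

$$
\frac d{dt}|x_l|\le\cos^2(q_l/2)\sin(2\psi_l)\,|x_l|+\varepsilon\max_{l'\sim l}|x_{l'}| . \tag{11}
$$

By (11) and Duhamel's formula, the flow over a time $s$ satisfies, for every noise path,

$$
\|D\varphi\|\le e^{(1+\varepsilon)s},\qquad\|D^2\varphi\|\le e^{2(1+\varepsilon)s}. \tag{12}
$$

We choose a large even integer $L\ge6/\kappa$, and then $\varepsilon_0$ small in terms of $L$. We assume $\varepsilon,\gamma\le\varepsilon_0$. The notation $o(1)$ refers to these two successive choices and is uniform in everything else.

**Step 1 (Good curves).** Assume that

$$
\sup_{t\le T}\big|\sqrt{2\gamma\Theta}\,(M^{1/2}B_t)_l\big|\le\varepsilon_0
$$

at all sites $l$ within distance $2T$ of $i$. This fails with probability at most $4(\Delta+1)^{2T}e^{-\varepsilon_0^2/(4\gamma\Theta T)}$, which is less than $1/2$ for small $\gamma$. At these sites, a trajectory with bounded initial velocity stays arbitrarily close to a free pendulum trajectory for a time $2L$, provided $\varepsilon_0$ is small.

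Assume also that $q_i(0)\in[\varrho/2,\varrho]$. Fix the noise and all initial positions and momenta except $p_i(0)$.

The stable manifold of the free pendulum is the zero set of $k(q,y)=y+2\sin(q/2)$ near the origin. A *good curve* at time $t$ is the image under $\varphi_t$ of an interval of values of $p_i(0)$, parametrised affinely as $\sigma:[-\varrho,\varrho]\to\mathbb T^N\times\mathbb R^N$, together with a site $j$ within distance $2T$ of $i$, such that:

- $\|\sigma'(0)\|=1$ and $\|\sigma''\|\le20$;
- at $\sigma(0)$ we have $|q_j|\le\varrho$ and $k(q_j,y_j)=0$;
- the vector $\sigma'(0)$ satisfies $|v_j+\dot v_j|\ge1/\sqrt2$.

At time $0$ there is a good curve with $j=i$. It is the segment with direction $(0,Me_i)$ centred where $y_i=-2\sin(q_i/2)$.

**Step 2 (Evolution of the centre).** Take a good curve and reset its time to zero. Let $x(s)$ be the image of $\sigma'(0)$ after a time $s\le2L$. Site $j$ follows the stable manifold, so $|q_j(s)|\le2\varrho e^{-s}$ up to an error that vanishes with $\varepsilon_0$. Up to such errors,

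$$
\frac d{ds}(v_j\pm\dot v_j)=\pm(v_j\pm\dot v_j)\mp(1-\cos q_j)v_j .
$$

Using (12), we find $|v_j+\dot v_j|\ge0.4\sqrt2\,e^s$ and $|v_j-\dot v_j|\le2$. Consequently

$$
0.4\le e^{-s}\|x(s)\|\le1.1\quad(0\le s\le2L),\qquad|v_j(s)|\ge\tfrac14e^s\quad(L\le s\le2L). \tag{13}
$$

**Step 3 (A new good curve).** Suppose that at least a time $2L$ remains before $T$. Put $h(s)=e^{-s}\|x(s)\|$. By (13), there is an integer $s\in[L/2,L-1]$ with $h(s+1)\ge h(s)-2/L$. Let $l$ be a site where $\|x(s+1)\|$ is attained.

This site is within distance $2T$ of $i$. Indeed, (11) with the weights $e^{\operatorname{dist}(i,l)}$ bounds the derivative of $(q_l,y_l)(t)$ with respect to $p_i(0)$ by $e^{2t-\operatorname{dist}(i,l)}$. At the chosen site this derivative is at least $1$, because the previous reparametrisations were dilations.

By (11), $e^{-t}|x_l(t)|\ge0.3$ on $[s,s+1]$, and

$$
\int_s^{s+1}\big(1-\cos^2(q_l/2)\sin2\psi_l\big)\,dt\le\frac{2/L+2\varepsilon}{0.3}=o(1).
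$$

Since $\dot\psi_l$ is bounded there, the direction of $x_l(s+1)$ is $o(1)$-close to $\pm(1,1)$.

We also get $\int_s^{s+1}\sin^2(q_l/2)\,dt=o(1)$. If $|y_l(s)|\ge10$, the pendulum would make a full turn with speed varying by less than a factor $2$, and this integral would be bounded below. So $|y_l(s)|<10$, and site $l$ is close to a free trajectory. The only free trajectory for which the integral vanishes is the upright equilibrium. By compactness, $(q_l,y_l)(s+1)=o(1)$ modulo $2\pi$.

Let $\varphi$ be the flow up to time $s+1$, and put $\tilde\sigma(\theta)=\varphi\big(\sigma(\theta/\|x(s+1)\|)\big)$ for $|\theta|\le2\varrho$. Then $\|\tilde\sigma'(0)\|=1$. From (12), (13) and $\|\sigma'\|\le1.1$,

$$
\|\tilde\sigma''\|\le\frac{22e^{-(s+1)}+1.1^3}{0.4^2}\le9 .
$$

At $\theta=0$, the function $k(\tilde\sigma_l(\theta))$ is $o(1)$ and has derivative $\pm\sqrt2+o(1)$. It therefore vanishes at some $\theta_0=o(1)$. Recentring at $\theta_0$ and rescaling by $\|\tilde\sigma'(\theta_0)\|=1+o(1)$ gives a good curve at time $s+1$, with site $l$. The parameter has been dilated by a factor between $0.3e^{s+1}$ and $1.2e^{s+1}$.

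**Step 4 (Exit and probability).** Let $T\ge2L$, and repeat Step 3 until the current time $t$ satisfies $s:=T-t\in[L,2L)$. Every repetition lasts at least $L/2$, so the total dilation lies between $e^{(1-3/L)t}$ and $e^{(1+3/L)t}$.

Flow the last good curve to time $T$ and dilate its parameter by $e^s$. By (12), the resulting curve has first derivative at most $1.3$ and second derivative at most $2$. By Step 2, at $\theta=0$ we have $q_j=o(1)$ and $|\partial_\theta q_j|\ge1/4$. Hence, for $\theta\in[\varrho/2,\varrho]$,

$$
|\partial_\theta q_j(T)|\ge1/5,\qquad|\sin q_j(T)|\ge\varrho/20=2\delta .
$$

We have $R_{ji}(T,0)=e^{\gamma T/2}\,\partial q_j(T)/\partial p_i(0)$. For $T$ large, (10) therefore holds on an interval of values of $p_i(0)$ of length at least $e^{-(1+\kappa)T}$, on which $|y_i(0)|\le1$.

Conditionally on everything we fixed, $y_i(0)=p_i(0)+\varepsilon(Jp(0))_i$ is a centred Gaussian variable of variance $\Theta$. The event $q_i(0)\in[\varrho/2,\varrho]$ has a positive probability depending only on $\Theta$, and is independent of the noise. This proves the proposition. ∎

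### 3.2 The lower bound for the lattice

*Proof of Theorem 1.* Put $\beta=(\alpha-\frac12)/2$ and $\kappa=\beta/100$. Take $\varepsilon_0\le\kappa$ from Proposition 7, and set

$$
T=(\tfrac12+\beta)\log(1/\gamma),\qquad\tau=e^{-3\kappa T},\qquad\eta=e^{-(1+2\kappa)T}.
$$

Below, $\gamma$ is small in terms of $\alpha,\Theta,\Delta$ only. In particular, (3) gives $\|\Phi_{s,t}\|\le e^{(1+\kappa)|t-s|}$.

Let $\mathcal A$ be the set of sites $i$ for which (10) holds for some $j$. Let $j(i)$ be the first such site, and put $\mathcal B=j(\mathcal A)$. These sets depend only on $q|_{[0,T]}$. By Proposition 7,

$$
\nu:=\frac{\mathbb E|\mathcal A|}N\ge ce^{-(1+\kappa)T}\ge e^{-2T},\qquad n\le2N\nu .
$$

*The main term.* For $s$ and $t$ in the two windows,

$$
\|R(t,s)-R(T,0)\|\le C\tau e^{(1+\kappa)T}\le\tfrac12e^{(1-\kappa)T}.
$$

So $\eta\|\hat R\|\le1$. Moreover, each $i\in\mathcal A'$ with $j(i)\in\mathcal B'$ contributes at least $\frac14e^{2(1-\kappa)T}$ to $\|\hat R\|_{\rm HS}^2$.

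A site $l$ of $\mathcal A$ or $\mathcal B$ can be missing from $\mathcal A'$ or $\mathcal B'$ only if $\int_I|y_l|\,dt>\delta$ on the relevant window $I$. As $y_l(t)$ is Gaussian with variance $\Theta$, this has probability at most $C_k\tau^k$ for every $k$. Since $\|R(T,0)\|\le e^{(1+\kappa)T}$, each site equals $j(i)$ for at most $e^{4\kappa T}$ sites $i$. Taking $k$ large, the expected number of sites of $\mathcal A$ that are lost is at most $N\nu/2$. Therefore

$$
\frac{\eta^2}{16}\,\mathbb E\|\hat R\|_{\rm HS}^2\ge\frac{N\nu}{128}\,e^{-6\kappa T}.
$$

*The error term.* Since $\gamma\le e^{-T}$,

$$
\frac\eta{\tau r}=\gamma^{-1/2}\tau^{-5/2}\eta=\gamma^\beta e^{11\kappa T/2}\le e^{-94\kappa T}.
$$

Thus all hypotheses of Proposition 3 hold for small $\gamma$. Its error term is at most

$$
CN\nu^{1-\kappa}e^{-23\kappa T}\le CN\nu e^{-21\kappa T},
$$

which is negligible compared with the main term. We conclude that

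$$
\Sigma_N+\frac{N\gamma}2\ge\frac{N\nu e^{-6\kappa T}}{200(T+2\tau)}\ge Ne^{-(1+8\kappa)T}\ge N\gamma^{1/2+\beta+8\kappa}.
$$

As $\frac12+\beta+8\kappa<\alpha<1$, this gives $\Sigma_N\ge N\gamma^\alpha$ for small $\gamma$. ∎

## 4 Outlook

### 4.1 Other couplings

The smallness of $\varepsilon$ is used only for Proposition 7 and the growth bound (3). A finite-time stretching estimate at stronger coupling could be inserted directly into Proposition 3.

The inertial form of the coupling is used in two places. It makes the forces bounded, and it makes the Hessian of the potential diagonal, so that moving one angle changes $K$ monotonically in Lemma 6. Our proof does not cover couplings such as $\cos(q_j-q_k)$, nor Fermi–Pasta–Ulam–Tsingou chains.

### 4.2 Towards sharp asymptotics

We do not expect the restriction $\alpha>1/2$ to be optimal. The one-degree-of-freedom analysis of [4] suggests the order $\gamma^{1/3}$ without coupling. With coupling, one expects $\Sigma_N/N$ to stay bounded away from zero as $\gamma\to0$ when $N$ is large. This remains open, as does the convergence of $\Sigma_N/N$ as $N\to\infty$.

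## References

1. M. Aizenman, A. Elgart, S. Naboko, J. Schenker, G. Stolz. Moment analysis for localization in random Schrödinger operators. *Invent. Math.* 163 (2006).
2. M. Aizenman, S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. *Comm. Math. Phys.* 157 (1993).
3. L. Arnold, G. Papanicolaou, V. Wihstutz. Asymptotic analysis of the Lyapunov exponent and rotation number of the random oscillator and applications. *SIAM J. Appl. Math.* 46 (1986).
4. P. Baxendale, L. Goukasian. Lyapunov exponents for small random perturbations of Hamiltonian systems. *Ann. Probab.* 30 (2002).
5. J. Bedrossian, A. Blumenthal, S. Punshon-Smith. A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations. *Invent. Math.* 227 (2022).
6. J. Bedrossian, S. Punshon-Smith. Chaos in stochastic 2d Galerkin–Navier–Stokes. *Comm. Math. Phys.* 405 (2024).
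7. C. Berke, E. Varvelis, S. Trebst, A. Altland, D. DiVincenzo. Transmon platform for quantum computing challenged by chaotic fluctuations. *Nat. Commun.* 13 (2022).
8. A. Blumenthal, J. Xue, Y. Yang. Lyapunov exponents for random perturbations of coupled standard maps. *Comm. Math. Phys.* 389 (2022).
9. M. Breden, H. Chu, J. S. W. Lamb, M. Rasmussen. Rigorous enclosure of Lyapunov exponents of stochastic flows. arXiv:2411.07064.
10. L. Bunimovich, Ya. Sinai. Spacetime chaos in coupled map lattices. *Nonlinearity* 1 (1988).
11. M. Hairer, S. Punshon-Smith, T. Rosati, J. Yi. Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier–Stokes equations. arXiv:2411.10419.
12. S. Kotani, B. Simon. Stochastic Schrödinger operators and Jacobi matrices on the strip. *Comm. Math. Phys.* 119 (1988).
13. T. Lelièvre, G. Stoltz. Partial differential equations and stochastic methods in molecular dynamics. *Acta Numer.* 25 (2016).
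14. Z. Lian, R. Liu, K. Lu. Unique ergodicity for the projective process of the 2D Navier–Stokes equation with nondegenerate noise. arXiv:2608.18075.
15. R. Livi, A. Politi, S. Ruffo. Distribution of characteristic exponents in the thermodynamic limit. *J. Phys. A* 19 (1986).
16. S. Punshon-Smith, T. Rosati. Unique ergodicity of projective cocycles over the 2D stochastic Navier–Stokes equations. arXiv:2609.01697.
17. D. Ruelle. Large volume limit of the distribution of characteristic exponents in turbulence. *Comm. Math. Phys.* 87 (1982).
18. Ya. Sinai, N. Chernov. Entropy of a gas of hard spheres with respect to the group of space-time shifts. *Trudy Sem. Petrovsk.* 8 (1982).
19. B. Uberuaga, M. Anghel, A. Voter. Synchronization of trajectories in canonical molecular-dynamics simulations: observation, explanation, and exploitation. *J. Chem. Phys.* 120 (2004).
20. Y. Yomdin. Volume growth and entropy. *Israel J. Math.* 57 (1987).
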